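# Gerstenhaber–Schack cohomology and derived three-dimensional field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every modular category, semisimple or not and in any characteristic, defines a derived three-dimensional topological field theory extended down to circles. This is a symmetric monoidal functor from the $(\infty,2)$-category of non-compact bordisms, which retains the full diffeomorphism groups, to the Morita $(\infty,2)$-category of dg algebras. For a finite dimensional Hopf algebra with ribbon double, the value on the two-sphere is dual to the Gerstenhaber–Schack complex, which thereby becomes a framed $E_3$-algebra. Rotation about an axis recovers the cyclic structure of Fiorenza and Kowalzig, and turns cyclic Gerstenhaber–Schack cohomology into an associative algebra whose commutator gives the bracket of degree $-2$. For the Borel part of a small quantum group at an $\ell$-th root of unity, this is the Kirillov–Kostant bracket on the nilpotent cone, and cyclic cohomology is the Rees algebra of $\mathcal U(\mathfrak g)$ at the infinitesimal character $\rho/\ell$.

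## 1. Introduction

### 1.1. Aims and objectives

The higher structure on Hochschild cohomology comes from surfaces. The cup product and the Gerstenhaber bracket are carried by a pair of pants, the cyclic operator by the rotation of a circle, and for a Calabi–Yau algebra the moduli spaces of surfaces of every genus act [Cos].

For the Gerstenhaber–Schack complex $C_{GS}(H)$, which controls the deformations of a bialgebra $H$ [GeSc], the search for a similar picture began with the question of a nonzero bracket. The brackets of degree $-1$ in [FaSo, Tai] turned out to vanish. Shoikhet [Sho] and Ginot and Yalin [GiYa] then obtained $E_3$-structures, whose bracket has degree $-2$. Fiorenza and Kowalzig [FiKo] found a cyclic structure when the antipode is involutive, defined cyclic Gerstenhaber–Schack cohomology, and used Connes' operator $B$ to write down another bracket of degree $-2$. How the cyclic structure and the three-dimensional one fit together was left open.

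All this suggests that $C_{GS}(H)$ is attached to the two-sphere by a three-dimensional field theory with values in complexes. We construct this theory, for an arbitrary modular category and including its extension to circles, and use it to answer the questions above.

Such a theory is predicted by physics [CDGG], and several parts of it are known. With values in vector spaces, it was built by De Renzi, Gainutdinov, Geer, Patureau-Mirand and Runkel [DGGPR], following [KeLy], and extended to circles by De Renzi [DeR1, DeR2]. These theories see only $H^0_{GS}(H)$. Schweigert and Woike [ScWo] constructed a differential graded modular functor, which has gluing along circles and mapping class group actions but no general three-manifolds. Czenky and Negron [CzNe] allowed complexes as labels in [DGGPR], and Negron [Neg] recently obtained a non-compact three-dimensional theory from the derived category. To our knowledge, two features of the present construction are new: it is at once derived, three-dimensional and extended to circles, and it is coherent over the whole homotopy type of the diffeomorphism groups. The second feature is essential here, since the bracket comes from a class in $\pi_1\mathrm{Diff}$ and is invisible to mapping class groups.

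We take from [CzNe] the idea that a derived state space should be the underived state space of a surface with points labelled by a resolution of the unit. A bordism then needs arcs joining these points, and there is no natural choice of either. Our observation is that no choice is needed. Arcs in a three-manifold can be made disjoint, so the systems of points and arcs form a contractible poset, and enlarging a system changes the complexes only by quasi-isomorphisms.

### 1.2. Main results

Let $\mathrm{Bord}^{nc}_{1,2,3}$ be the $(\infty,2)$-category of oriented circles, surfaces, and three-dimensional bordisms each of whose components meets the incoming surface, with the usual signature extension. Its spaces of $2$-morphisms are disjoint unions of spaces $B\mathrm{Diff}_\partial(W)$. Let $\mathrm{Mor}(k)$ be the $(\infty,2)$-category of dg algebras, bimodules and bimodule maps. In Theorem 3.5 we prove:

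**Theorem A.** *Let $\mathcal C$ be a modular category with coend $L$ and projective generator $Q$. There is a symmetric monoidal functor of $(\infty,2)$-categories*
$$\mathcal Z:\mathrm{Bord}^{nc}_{1,2,3}\longrightarrow \mathrm{Mor}(k)$$
*with $\mathcal Z(S^1)=\mathrm{End}(Q)$, whose value on a connected surface of genus $g$ with $r$ incoming and $s$ outgoing circles is*
$$\mathrm{RHom}_{\mathcal C}(L^{\otimes g}\otimes Q^{\otimes r},Q^{\otimes s})^*.$$
*On closed surfaces and the bordisms between them, $H^0\mathcal Z$ is the theory of* [DGGPR].

Restricting to spheres in Theorem 4.1, we obtain a three-dimensional counterpart of the cyclic Deligne conjecture.

**Theorem B.** *Let $H$ be a finite dimensional Hopf algebra whose Drinfel'd double is ribbon. Then $C_{GS}(H)$ is an algebra over the framed little $3$-discs operad, with the Yoneda product as its product in cohomology. More generally, every compact connected oriented three-manifold $W$ bounded by $r+s$ parametrised spheres, $s\ge1$, gives operations*
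$$C_\bullet(B\mathrm{Diff}_\partial W)\otimes C_{GS}(H)^{\otimes r}\to C_{GS}(H)^{\otimes s},$$
*coherently compatible with gluing.*

In particular $SO(3)$ acts. Write $HC^\bullet_{GS}(H)$ for the equivariant cohomology with respect to $SO(2)$, a module over $k[u]=H^\bullet(BSO(2))$. Corollary 4.3 and §4.3 give:

**Theorem C.** *In the situation of Theorem B, $HC^\bullet_{GS}(H)$ is an associative $k[u]$-algebra whose commutator is $u$ times a lift of the bracket of degree $-2$.*

*If $S^2=\mathrm{id}$ and both $H$ and $H^*$ are unimodular, then for the canonical ribbon structure the action of $SO(2)$ is the cyclic structure of* [FiKo]. *Consequently $2B=0$ on $H^\bullet_{GS}(H)$.*

So the bracket is detected by the product on cyclic cohomology, rather than by $B$. Theorem 5.2 shows that it is far from zero.

**Theorem D.** *Let $\mathfrak g$ be a complex simple Lie algebra, and let $H=\mathfrak u_q(\mathfrak b)$ at a root of unity of order $\ell$ as in §5. The bracket of degree $-2$ on $H^\bullet_{GS}(H)\cong\mathbb C[\mathcal N]$ is a nonzero multiple of the Kirillov–Kostant bracket of the nilpotent cone. The algebra $HC^\bullet_{GS}(H)$ is the Rees algebra of the quotient of $\mathcal U(\mathfrak g)$ by the central character of the Verma module of highest weight $\rho/\ell-\rho$.*

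Theorem D also shows that a non-compactness condition is unavoidable in Theorem A: in a theory defined on all bordisms, $\mathcal Z(S^2)$ would have finite dimensional cohomology. We do not extend the theory to points. Nor do we attempt a comparison with the constructions of [Neg, ScWo] or with the $E_3$-structures of [GiYa, Sho].

### 1.3. Notation

The field $k$ is algebraically closed, of any characteristic. Complexes are graded cohomologically, $(-)^*$ denotes duals, and $D(A)$ is the derived $\infty$-category of a dg algebra $A$. We write $|\mathcal K|$ for the classifying space of a category $\mathcal K$, and $\mathbb T=SO(2)$.

A *modular category* is a finite ribbon category with nondegenerate braiding. Its unit is $\mathbf 1$, its twist is $\theta$, and $L=\int^X X^*\otimes X$. Coproducts and coactions are written in Sweedler notation. The homotopical tools we use are collected in Appendix A.

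## 2. Gerstenhaber–Schack cohomology and bordisms

### 2.1. The Gerstenhaber–Schack complex

Let $H$ be a finite dimensional Hopf algebra and $\mathcal C_H$ the category of its finite dimensional Hopf bimodules. The unit object is $H$, and $\mathcal C_H$ is equivalent to the category of finite dimensional modules over the Drinfel'd double. A ribbon element of the double therefore makes $\mathcal C_H$ modular. By [KaRa], one exists if $S^2=\mathrm{id}$ and $H$ and $H^*$ are unimodular, and also if $S^2$ and the groups of grouplikes of $H$ and $H^*$ have odd order.

Let $X_p=H^{\otimes(p+2)}$ be the bar resolution of $H$, with outer actions and diagonal coactions. Let $Y^q=H^{\otimes(q+2)}$ be the cobar resolution, with diagonal actions and outer coactions. Then
$$\mathrm{Hom}_{\mathcal C_H}(X_p,Y^q)=\mathrm{Hom}_k(H^{\otimes p},H^{\otimes q})$$
is the Gerstenhaber–Schack bicomplex, and $C_{GS}(H)$ is its total complex. Since $X_p$ is induced from a bicomodule and $Y^q$ is cofree as a bicomodule, there are no higher extensions between them. Hence, as in [Tai],
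$$C_{GS}(H)\simeq \mathrm{RHom}_{\mathcal C_H}(\mathbf 1,\mathbf 1).\tag{2.1}$$

### 2.2. The underived field theory

From now on $\mathcal C$ is any modular category, $Q$ is a projective generator, and $A=\mathrm{End}(Q)$. Projective objects are injective and form a tensor ideal. The modified trace [DGGPR, §2] gives natural isomorphisms
$$\mathrm{Hom}(Y,X)^*\cong\mathrm{Hom}(X,Y)\qquad(X,Y\text{ projective}).\tag{2.2}$$
The coend $L$ is the quotient of $Q^*\otimes Q$ that identifies the two actions of $A$ [KeLy, §5.1].

We recall the theory of [DGGPR, Thm. 1.1 and §4]. Its objects are closed oriented surfaces with a Lagrangian subspace of $H_1(-;\mathbb R)$ and finitely many framed points coloured by objects of $\mathcal C$. Its morphisms are bordisms with an integer *weight* and a coloured ribbon graph. They must be *admissible*: each component that misses the incoming boundary contains an edge of projective colour. Under composition, weights add up to a Maslov index. There is a symmetric monoidal functor $V$ from this category to vector spaces with the following properties.

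* **(V1)** $V$ is multilinear in the colours of coupons and invariant under isotopy. It takes the same value on two admissible graphs that differ only inside a ball and have the same Reshetikhin–Turaev value there.
* **(V2)** If $\Sigma$ is connected of genus $g$, with points coloured $X_1,\dots,X_r$ in a disc $D$, then
$$V(\Sigma)\cong\mathrm{Hom}(L^{\otimes g}\otimes X_1\otimes\dots\otimes X_r,\mathbf 1)^*.$$
A graph in $D\times[0,1]$ acts through its Reshetikhin–Turaev value. For $g=0$, evaluation at a morphism $f$ is the value of $V$ on the ball containing a single coupon $f$.
* **(V3)** If $N$ is connected with boundary $\Sigma$, then $V(\Sigma)$ is spanned by the vectors defined by admissible graphs in $N$.

Raising a weight by one multiplies $V$ by a fixed nonzero scalar, the anomaly. When this scalar is $1$, Lagrangians and weights can be omitted in all that follows.

### 2.3. The bordism $(\infty,2)$-category

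An object is a finite set $c$, standing for $c\times S^1$. A *surface* $\Sigma:c\to c'$ is a compact oriented surface whose collared boundary is parametrised by incoming circles $c\times S^1$ and outgoing circles $c'\times S^1$. A *bordism* $W:\Sigma_0\Rightarrow\Sigma_1$ is a compact oriented three-manifold with corners. Its boundary consists of $\Sigma_0$, $\Sigma_1$, and one collared cylinder $S^1\times J$ for each boundary circle, where the interval $J$ may be reparametrised. We always require that **every component of $W$ meets $\Sigma_0$**.

Let $\widehat\Sigma$ be obtained by capping the boundary circles with standard discs. We colour their framed centres by $Q$ for incoming and by $Q^*$ for outgoing circles. Likewise $\widehat W$ is obtained by filling in solid cylinders, whose cores are coloured $Q$.

For composable surfaces, the *gluing bordism*
$$G:\widehat\Sigma\sqcup\widehat{\Sigma'}\longrightarrow\widehat{\Sigma\cup\Sigma'}$$
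is a cylinder with a one-handle attached along each pair of matching caps. A strand coloured $Q$ runs through each handle and joins the two centres; compare [HoRu]. These bordisms are associative, since their handles are disjoint. For bordisms $W,W'$ lying side by side,
$$\widehat{W\cup W'}\circ G=G\circ(\widehat W\sqcup\widehat{W'}).\tag{2.3}$$
Indeed, both sides arise by slitting each common cylinder $S^1\times J$ along its lower part and filling the slit with a solid cylinder around a $Q$-strand. They differ only in the height of the slit.

The signature extension is defined as follows. Each surface $\Sigma$ carries a Lagrangian of $\widehat\Sigma$, and each bordism carries a weight. Vertical composition is that of the $\widehat W$ in §2.2. We give $G$ weight zero, equip $\Sigma\cup\Sigma'$ with the Lagrangian pushed forward along $G$, and give $W\cup W'$ the unique weight for which (2.3) holds. A Maslov index with two equal arguments is zero, so $G$ remains associative. Associativity and interchange for the weights then follow by pasting the squares (2.3).

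An *$(m,n)$-grid* consists of finite sets $c_0,\dots,c_m$, surfaces $\Sigma^i_a:c_{i-1}\to c_i$ for $1\le i\le m$ and $0\le a\le n$, and bordisms $W^i_a:\Sigma^i_{a-1}\Rightarrow\Sigma^i_a$, all glued smoothly. Omitting an inner index composes the adjacent pieces, and omitting an outer index deletes them. An *$I$-labelled* grid is a disjoint union of grids indexed by a finite set $I$. A partially defined map of finite sets merges or discards the summands.

Let $\mathbb G(I,m,n)$ be the category of smooth families of $I$-labelled grids over manifolds $U\cong\mathbb R^d$, with pullback squares as morphisms. Its classifying space is the moduli space of such grids (§A.1).

**Definition 2.1.** $\mathrm{Bord}^{nc}_{1,2,3}$ is the symmetric monoidal $(\infty,2)$-category presented by the spaces $|\mathbb G(I,m,n)|$, with identities supplied by cylinders as in §A.2.

## 3. The derived field theory

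### 3.1. Markings

**Definition 3.1.** Consider one column of a grid, with surfaces $\Sigma_0,\dots,\Sigma_n$ and bordisms $W_1,\dots,W_n$. A *marking* of it consists of:

1. finite sets $x_a$ of framed points in the interior of $\Sigma_a$, meeting every component;
2. sets $T_a$ of disjoint neatly embedded framed arcs in $W_a$, each running from a point of $x_{a-1}$ to a point of $x_a$, with exactly one arc ending at each point of $x_a$.

Consecutive arcs are required to fit together smoothly. A marking of a grid is a marking of each of its columns. Markings are partially ordered by inclusion.

Arcs may be knotted and linked, and a point of $x_{a-1}$ need not lie on an arc of $T_a$.

Markings compose horizontally by taking unions. They compose vertically by prolonging the arcs of $T_{a+1}$ backwards through $W_a$ and discarding the remaining arcs of $T_a$. Both operations preserve inclusions, are associative, and commute with each other.

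Let $\mathbb M(I,m,n)$ be the category of smooth families of marked grids. A morphism is a morphism in $\mathbb G(I,m,n)$ for which the marking of the source contains the pullback of the marking of the target. The forgetful functor to $\mathbb G(I,m,n)$ is natural in $I$ and commutes with all face maps.

**Lemma 3.2.** *The map $|\mathbb M(I,m,n)|\to|\mathbb G(I,m,n)|$ is a weak equivalence.*

*Proof.* By §A.1, it suffices to fix a family of grids over $U$ and a point $b\in U$, and to show that the poset $\mathcal P$ of germs at $b$ of markings is weakly contractible.

Let $\mathcal F\subset\mathcal P$ be a finite, possibly empty, subset. We construct a marking of the fibre over $b$ that is disjoint from all members of $\mathcal F$. In each column, choose a new point in every component of $\Sigma_n$. Every component of $W_n$ meets $\Sigma_{n-1}$, so these points can be joined by arcs to new points of $\Sigma_{n-1}$. Since $1+1<3$, general position makes the arcs embedded, mutually disjoint, and disjoint from the finitely many given arcs. Add a new point to each component of $\Sigma_{n-1}$ that has not been reached, and continue downwards. Finally choose framings.

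A local trivialisation extends this marking to a germ $\mu_0$. By compactness, it is disjoint from every $\mu\in\mathcal F$ near $b$. Thus $\mu\mapsto\mu\cup\mu_0$ is an order preserving map $\mathcal F\to\mathcal P$, and
$$\mu\ \subseteq\ \mu\cup\mu_0\ \supseteq\ \mu_0.$$
So $\mathcal P$ is nonempty and each inclusion $|\mathcal F|\to|\mathcal P|$ is nullhomotopic. Every sphere in $|\mathcal P|$ lies in some $|\mathcal F|$, which proves the claim. ∎

Arguments of this kind are familiar from the study of moduli spaces of manifolds; see [GaRW, §6].

### 3.2. The complex of a marked surface

Fix a projective resolution $\varepsilon:P\to\mathbf 1$ in $\mathcal C$, with $P_d$ in degree $-d$. For a surface $\Sigma:c\to c'$ with marking $x$, put
$$M(\Sigma,x)=\bigoplus_{d:\,x\to\mathbb N}V\big(\widehat\Sigma;(P_{d(p)})_{p\in x}\big)\otimes\bigotimes_{p\in x}k[d(p)].$$
The last factor is an unordered tensor product of graded lines and supplies the Koszul signs. The differential is the sum, over $p\in x$, of the cylinders carrying the differential of $P$ on the strand through $p$. Coupons at the centres of the caps make $M(\Sigma,x)$ a complex of $(A^{\otimes c},A^{\otimes c'})$-bimodules. It lies in nonpositive degrees and is finite dimensional in each of them.

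A marked bordism $(W,T):(\Sigma_0,x_0)\Rightarrow(\Sigma_1,x_1)$ gives a map
$$M(W,T):M(\Sigma_0,x_0)\to M(\Sigma_1,x_1).$$
To define it, colour the arcs of $T$ by the terms of $P$, attach a short strand ending in a coupon $\varepsilon$ to each unused point of $x_0$, and apply $V$ to $\widehat W$. Here $\varepsilon$ is zero on $P_d$ for $d>0$. The bordism is admissible because each of its components meets the incoming boundary. Sliding coupons along strands shows that $M(W,T)$ is a chain map of bimodules.

For $x\subseteq x'$, the cylinder with vertical arcs over $x$ gives a *restriction map* $M(\Sigma,x')\to M(\Sigma,x)$.

**Lemma 3.3.** *The maps $M(W,T)$ respect vertical composition. The restriction maps are quasi-isomorphisms, are transitive, and intertwine $M(W,T')$ with $M(W,T)$ for every inclusion of markings of $W$.*

*Proof.* A strand that ends in a coupon $\varepsilon$ can be retracted along itself to a short standard strand, whatever its knotting and framing. The graph of a vertical composite differs from the graph of the composite marking only by such retractions. The same holds for the two graphs in the intertwining relation: both reduce to $T$ together with a coupon $\varepsilon$ at every other incoming point. Transitivity is a special case of composition.

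For the quasi-isomorphism we may assume that $\Sigma$ is connected. By (V2), restriction is obtained by applying an additive functor to the map $P^{\otimes x'}\to P^{\otimes x}$ induced by $\varepsilon$. As $x$ is nonempty, this is a map between projective resolutions of $\mathbf 1$ over the identity, and hence a homotopy equivalence. ∎

### 3.3. Gluing along circles

Let $\Sigma:c\to c'$ and $\Sigma':c'\to c''$ have markings $x$ and $x'$. Continue the marked points vertically through $G$. Coupons slide through the handles, so $V(G)$ induces a map
$$M(\Sigma,x)\otimes_{A^{\otimes c'}}M(\Sigma',x')\longrightarrow M(\Sigma\cup\Sigma',x\cup x').\tag{3.1}$$
These maps are associative and commute with restriction. They commute with the maps $M(W,T)$ by (2.3), since the diffeomorphism there can be supported away from the arcs.

**Lemma 3.4.** *The map* (3.1) *is an isomorphism, and its source computes the derived tensor product.*

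*Proof.* Fix projective colours at the points of $x$ and $x'$. Every component then carries a projective colour. For projective $Y$, the functor
$$X\mapsto\mathrm{Hom}(Y\otimes X,\mathbf 1)^*=\mathrm{Hom}(Y,X^*)^*$$
is exact. By (V2), the state space is therefore exact in the colour of each cap, and so defines an exact functor on the Deligne product [EGNO, Prop. 1.11.2]. This says that the terms of $M(\Sigma,x)$ are flat over $A^{\otimes c'}$. The complex is bounded above, so the second assertion follows.

For the first assertion we attach the handles one at a time. Let $F$ be a closed coloured surface with two distinguished points coloured $Q^*$ and $Q$, and with a further projective colour on every component. Let $F'$ result from surgery at the two points. We must show that
$$V(F)/(av-va)\longrightarrow V(F')\tag{3.2}$$
is bijective, where $a$ runs through $A$ and $v$ through $V(F)$.

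Fill the components of $F$ by handlebodies and attach the one-handle. By (V3) and monoidality, admissible graphs in the resulting manifold span $V(F')$. Make such a graph transverse to the cocore disc of the handle, and push a finger of a projective edge through this disc. By (V1), the strands crossing the disc can be fused into one, whose colour $X$ is projective. Write $\mathrm{id}_X$ as a sum of maps factoring through $Q$. This expresses the graph as a sum of graphs that cross the handle in a single $Q$-strand, and these lie in the image. Hence (3.2) is surjective.

It remains to compare dimensions. Suppose first that the two points lie on the same component. By (V2) and right exactness, forming the quotient replaces $Q^*\otimes Q$ by $L$. The result is the space (V2) for a surface of genus one higher, as required.

If the points lie on different components, the two state spaces have the form
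$$\mathrm{Hom}(Q^*\otimes Y_1,\mathbf 1)^*\qquad\text{and}\qquad \mathrm{Hom}(Y_2\otimes Q,\mathbf 1)^*,$$
where $Y_1$ and $Y_2$ are projective and include the factors $L$. By (2.2), the first space is $\mathrm{Hom}(Q,Y_1)$. Their tensor product over $A$ is therefore $\mathrm{Hom}(Y_2\otimes Y_1,\mathbf 1)^*$, the space (V2) for the connected sum. In both cases the two sides of (3.2) have the same finite dimension. ∎

### 3.4. Forgetting the markings

**Theorem 3.5.** *There is a symmetric monoidal functor $\mathcal Z:\mathrm{Bord}^{nc}_{1,2,3}\to\mathrm{Mor}(k)$ whose value on any family of marked grids is given by the algebras $A^{\otimes c}$, the bimodules $M(\Sigma,x)$ and the maps $M(W,T)$. It has the properties stated in Theorem A.*

*Proof.* We use the categories $\mathcal A_m(I)$ and the spaces $\mathcal T(I,m,n)$ of §A.2.

Take a marked $(m,n)$-grid. For its $a$-th row of surfaces put $M_{ii}=A^{\otimes c_i}$. For $i<j$, let $M_{ij}$ be the complex of the marked surface $\Sigma_a^{i+1}\cup\dots\cup\Sigma_a^j$. By Lemma 3.4, the maps (3.1) make this an object of $\mathcal A_m$. By Lemma 3.3 and (2.3), the bordisms join these objects into a functor $[n]\to\mathcal A_m$ that is the identity on the algebras. As $V$ is symmetric monoidal, an $I$-labelled grid gives a functor $[n]\to\mathcal A_m(I)$.

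Now take a smooth family of marked grids over $U$. It is locally trivial by isotopy extension. So the complexes of its fibres form local systems on $U$, with transport given by mapping cylinders, and all the maps just described are flat. Since $U$ is contractible, we may pass to flat sections, and pulling back along any $U'\to U$ is an isomorphism on these. Together with the restriction maps, this defines a functor
$$\mathbb M(I,m,n)\longrightarrow\mathrm{Fun}([n],\mathcal A_m(I)).$$
By Lemma 3.3, it sends every morphism to an objectwise quasi-isomorphism. It is natural in $I$. It commutes with horizontal faces by the definition of $M_{ij}$, and with vertical faces by Lemma 3.3. We obtain maps
$$|\mathbb G(I,m,n)|\xleftarrow{\ \simeq\ }|\mathbb M(I,m,n)|\longrightarrow\mathcal T(I,m,n),$$
natural in $I$ and in all face maps. The left one is an equivalence by Lemma 3.2. Inverting it gives a symmetric monoidal functor of non-unital $(\infty,2)$-categories.

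By §A.2, it remains to check that cylinders go to identities. A cylinder $\Sigma\times J$, marked with vertical arcs, acts as the identity, also in families. For the cylinder from one circle to one circle, marked with one point, the augmentation $\varepsilon$ gives a quasi-isomorphism of bimodules
$$\mathrm{Hom}(P\otimes Q,Q)^*\simeq\mathrm{Hom}(Q,Q)^*,$$
and the right side is $A$ by (2.2). This constructs $\mathcal Z$.

For a connected surface with one marked point, (V2) gives
$$\mathcal Z(\Sigma)\simeq\mathrm{Hom}(P\otimes L^{\otimes g}\otimes Q^{\otimes r},Q^{\otimes s})^*,$$
which is the formula in Theorem A. For closed $\Sigma$, applying $\varepsilon$ at all marked points gives a map $M(\Sigma,x)\to V(\Sigma)$. It is an isomorphism on $H^0$ by right exactness, and it commutes with bordisms by the retraction argument of Lemma 3.3. ∎

## 4. Higher structures on the Gerstenhaber–Schack complex

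### 4.1. The Gerstenhaber–Schack complex as a framed $E_3$-algebra

Put $R=\mathcal Z(S^2)^*\simeq\mathrm{RHom}_{\mathcal C}(\mathbf 1,\mathbf 1)$. For $\mathcal C=\mathcal C_H$, this is $C_{GS}(H)$ by (2.1).

**Theorem 4.1.** *The complex $R$ carries the operations of Theorem B. In particular, it is a framed $E_3$-algebra whose product induces the Yoneda product.*

*Proof.* On endomorphisms of the empty object, $\mathcal Z$ is a symmetric monoidal functor from closed surfaces and their bordisms to $D(k)$. Its values are bounded above and finite dimensional in each degree, and linear duality is symmetric monoidal on such complexes. Spheres have no first homology, so bordisms of weight zero between unions of spheres are closed under composition. Regarding $W$ as a bordism from $s$ spheres to $r$ spheres and dualising gives the operations.

The complement of a configuration of framed little discs is a bordism from the outer sphere to the inner ones, and operadic composition is gluing. Hence $R$ is a framed $E_3$-algebra.

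To find its product, mark the complement of two discs with one straight arc to each inner sphere. Filling in balls with coupons $f,g:P\to\mathbf 1$ produces a ball containing $f\otimes g:P\otimes P\to\mathbf 1$. By (V2) the product is therefore the tensor product of extensions, which agrees with the Yoneda product. ∎

The space of binary operations of $E_3$ is a two-sphere. Its fundamental class gives the bracket $\{-,-\}$ of degree $-2$ on $H^\bullet(R)$.

### 4.2. Rotations about an axis

Let $\mathbb T\subset SO(3)$ be the group of rotations about the vertical axis. Two little discs centred on this axis define a $\mathbb T$-equivariant product on $R$, which we call the *axial product*.

On the algebraic side, the twist defines an action of $\mathbb T$ on $D(A)$ (§A.3). Since $\theta_{\mathbf 1}=\mathrm{id}$, the unit is a fixed object. So $\mathbb T$ acts on $\mathrm{REnd}(\mathbf 1)$, compatibly with composition.

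**Proposition 4.2.** *There is a $\mathbb T$-equivariant equivalence $R\simeq\mathrm{REnd}(\mathbf 1)$ that identifies the axial product, equivariantly, with composition.*

*Proof.* Let $D_+$ and $D_-$ be disjoint open polar caps of $S^2$. Define a category $\mathcal K$ as follows. An object is a smooth family, over some $U\cong\mathbb R^d$, of nonempty finite sets $x=x_+\sqcup x_-$ of framed points in $D_+\sqcup D_-$. A morphism $(U',x')\to(U,x)$ is a pair of smooth maps $U'\to U$ and $\varphi:U'\to\mathbb R$ such that $x'$, rotated through the angle $\varphi$, contains the pullback of $x$. The full turn $\varphi=2\pi$ is a natural automorphism of the identity functor, and the quotient $\mathcal K/\mathbb Z$ maps to the category of marked spheres.

Let $\mathcal K_+$, $\mathcal K_-$ and $\mathcal K_0$ be the full subcategories on which, respectively, $x_-$ is empty, $x_+$ is empty, and neither is empty. The proof of Lemma 3.2 shows that all four categories have the homotopy type of $B\mathbb R$, which is a point. Each of their quotients by $\mathbb Z$ therefore presents the map $B\mathbb T\to B\mathrm{Diff}(S^2)$.

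The Reshetikhin–Turaev calculus gives functors
$$F_\pm(x)=P^{\otimes x_\pm}$$
from $\mathcal K$ to complexes in $\mathcal C$. To define them, choose for each object a point of $U$ and isotopies from $x_\pm$ to standard configurations in $D_\pm$. A morphism acts by the framed braid that it sweeps out, followed by $\varepsilon$ at the forgotten points. The augmentations $F_\pm\to\mathbf 1$ are natural quasi-isomorphisms. With a suitable orientation of $\mathbb T$, the full turn acts on $F_+$ by $\theta$ and on $F_-$ by $\theta^{-1}$. The ribbon identity $(\theta_X)^*=\theta_{X^*}$ now shows that both $F_+$ and the contravariant functor $F_-^*$ are equivariant in the sense of §A.3.

Placing the coupon of (V2) on the axis gives a natural isomorphism
$$M(S^2,x)^*\cong\mathrm{Hom}(F_+(x),F_-(x)^*).$$
Either $F_+(x)$ is a projective resolution or $F_-(x)^*$ is an injective resolution, so this complex computes $\mathrm{RHom}$. The equivariant quasi-isomorphisms $F_+\to\mathbf 1\to F_-^*$ thus identify it with $\mathrm{REnd}(\mathbf 1)$ as a local system on $|\mathcal K/\mathbb Z|=B\mathbb T$.

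For $x\in\mathcal K_0$, mark the outer sphere of the axial configuration with $x$, the upper inner sphere with $x_+$, and the lower one with $x_-$. Join corresponding points through two rotation invariant solid cylinders $D_\pm\times[0,1]$. By (V2), the resulting map is
$$\mathrm{Hom}(\mathbf 1,F_-^*)\otimes\mathrm{Hom}(F_+,\mathbf 1)\longrightarrow\mathrm{Hom}(F_+,F_-^*),$$
given by composition. The identifications of the three terms with $\mathrm{REnd}(\mathbf 1)$ are restrictions of the single one made over $\mathcal K$. This proves the assertion about products. ∎

Put $HC^\bullet=H^\bullet(R^{h\mathbb T})$. The twist is a central unit $\theta\in A$, and we form the dg algebra
$$A_\theta=A\otimes\Lambda[e],\qquad |e|=-1,\qquad de=\theta-1.$$

**Corollary 4.3.** *With the axial product, $HC^\bullet$ is the associative $k[u]$-algebra $\mathrm{Ext}^\bullet_{A_\theta}(\mathbf 1,\mathbf 1)$. For $f,g\in HC^\bullet$ with images $\bar f,\bar g$ in $H^\bullet(R)$, there is a class $b\in HC^\bullet$ such that*
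$$fg-(-1)^{|f||g|}gf=u\,b,\qquad \bar b=\pm\{\bar f,\bar g\}.$$

*Proof.* The first statement is Proposition 4.2 combined with §A.3.

The sphere of binary operations gives a class in $H^\bullet_{\mathbb T}(S^2;R)$ whose restrictions to the two poles are $fg$ and $(-1)^{|f||g|}gf$. By the Leray–Hirsch theorem it has the form $a+\omega b$, where $a,b\in HC^\bullet$ and $\omega$ is the equivariant Thom class of the first pole. The class $\omega$ restricts to $u$ and to $0$ at the poles, and to a generator of $H^2(S^2)$ when equivariance is forgotten. Both formulas follow. ∎

### 4.3. The cyclic structure on the diagonal complex

Suppose now that $S^2=\mathrm{id}$ and that $H$ and $H^*$ are unimodular. The Drinfel'd element is then a ribbon element [KaRa]. The corresponding twist of a right Yetter–Drinfel'd module is $m\mapsto m_{(0)}\triangleleft m_{(1)}$. On a Hopf bimodule, it and its inverse are
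$$\theta(m)=m_{(-2)}S(m_{(1)})\,m_{(0)}\,S(m_{(-1)})m_{(2)},\qquad
\theta^{-1}(m)=m_{(2)}S(m_{(-1)})\,m_{(0)}\,S(m_{(1)})m_{(-2)}.\tag{4.1}$$
Indeed, both maps are left $H$-linear, and on left coinvariants they reduce to the Yetter–Drinfel'd twist and its inverse.

In [FiKo, §3], the columns and rows of the bicomplex are given para-cocyclic operators $\tau_{\rm alg}$ and $\tau_{\rm coalg}$. Their product makes the diagonal $C^n_{\rm diag}(H)=\mathrm{Hom}_k(H^{\otimes n},H^{\otimes n})$ a cocyclic module.

**Theorem 4.4.** *The totalisation of $C^\bullet_{\rm diag}(H)$ is $\mathbb T$-equivariantly equivalent to $R$, up to the orientation of $\mathbb T$. In particular, $HC^\bullet$ is the cyclic Gerstenhaber–Schack cohomology of* [FiKo].

*Proof.* We lift the two operators to the resolutions of §2.1. Abbreviate $a_{(j)}=a^1_{(j)}\cdots a^p_{(j)}$, and define a bimodule endomorphism $t$ of $X_p$ by
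$$t(1\otimes a^1\otimes\dots\otimes a^p\otimes1)=a_{(3)}\otimes S(a_{(2)})\otimes a^1_{(1)}\otimes\dots\otimes a^p_{(1)}.$$
The left and right coactions on the right side produce the factors $a_{(5)}S(a_{(4)})a_{(1)}$ and $a_{(6)}S(a_{(3)})a_{(2)}$. Since $S=S^{-1}$, the terms with adjacent indices cancel. Hence $t$ is also a bicomodule map.

Dually, let $\pi:Y^q\to H^{\otimes q}$ apply the counit to the outer factors, and define a bicomodule endomorphism $s$ of $Y^q$ by
$$\pi s(a\otimes b^1\otimes\dots\otimes b^q\otimes c)=aS(b^1)\triangleright(b^2\otimes\dots\otimes b^q\otimes c),$$
where $\triangleright$ is the diagonal action. The antipode identities show that $\pi s$, and hence $s$, is a bimodule map. In degree zero, $t$ and $s$ are the identity.

Under the identification of §2.1, the formulas of [FiKo, §§3.1.3 and 3.2.3] read $\tau_{\rm alg}f=f\circ t$ and $\tau_{\rm coalg}f=s\circ f$. The para-cocyclic relations and the formulas for the powers given there involve only the bimodule structure of the target, respectively the bicomodule structure of the source. Apply them to the bimodule $X_p$ and the bicomodule $Y^q$, and compare with (4.1). We find that $X_\bullet$ is a paracyclic and $Y^\bullet$ a para-cocyclic object of $\mathcal C_H$, with
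$$t^{p+1}=\theta^{-1},\qquad s^{q+1}=\theta.$$
Thus both are equivariant diagrams on the paracyclic category $\Lambda_\infty$.

The iterated product $X_p\to H$ is invariant under $t$, and the iterated coproduct $H\to Y^q$ is invariant under $s$. They therefore induce a $\mathbb T$-equivariant map
$$\mathrm{REnd}(\mathbf 1)\longrightarrow\lim_{[n]\in\Lambda_\infty}\mathrm{RHom}(X_n,Y^n).$$
By §2.1 and §A.3, the target is the totalisation of $C^\bullet_{\rm diag}(H)$ with its circle action. The map is an equivalence by (2.1) and the Eilenberg–Zilber theorem. Now apply Proposition 4.2. ∎

**Corollary 4.5.** *Under the same hypotheses, $2B=0$ on $H^\bullet_{GS}(H)$, and $B$ is a derivation of the Yoneda product. In characteristic different from $2$, the bracket of degree $-1$ generated by $B$ and the bracket $\pm Bf\smallsmile Bg$ of* [FiKo] *both vanish.*

*Proof.* Up to sign, $B$ is the action of the fundamental class of $\mathbb T$. This class has order two in $H_1(SO(3);\mathbb Z)$. It acts as a derivation because the axial product is equivariant. ∎

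## 5. The case of small quantum groups

Let $k=\mathbb C$. Let $\mathfrak g$ be a simple Lie algebra with root system $\Phi$, Borel subalgebra $\mathfrak b=\mathfrak t\oplus\mathfrak n$ and nilpotent cone $\mathcal N$, and let $\rho$ be half the sum of the positive roots. We identify $\mathfrak t$ with $\mathfrak t^*$ by the invariant form for which short roots have square length $2$. Let $\ell$ be odd, larger than the Coxeter number, prime to the determinant of the Cartan matrix, and prime to $3$ in type $G_2$. Fix a primitive $\ell$-th root of unity $q$ and a logarithm of it.

Take $H=\mathfrak u_q(\mathfrak b)$. Its double is ribbon by §2.1. The small quantum group $\mathfrak u_q(\mathfrak g)$ is the quotient of the double by a group of central grouplikes, hence a direct factor as an algebra, and it inherits its standard ribbon element. By Corollary 4.3 and Morita invariance, we may compute $HC^\bullet=HC_{GS}^\bullet(H)$ using $A=\mathfrak u_q(\mathfrak g)$.

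Let $Z=A\otimes_H\mathbb C$ be the baby Verma module of highest weight zero. Ginzburg and Kumar [GiKu] proved that
$$\mathrm{Ext}^\bullet_A(\mathbb C,\mathbb C)=\mathbb C[\mathcal N],\qquad \mathrm{Ext}^\bullet_A(Z,\mathbb C)=\mathrm{Ext}_H^\bullet(\mathbb C,\mathbb C)=\mathrm{Sym}(\mathfrak n^*),\tag{5.1}$$
with linear functions in degree $2$. These isomorphisms respect weights. Here $M\langle\gamma\rangle$ denotes a $\mathbb Z\Phi$-graded module with its degrees raised by $\ell\gamma$, and a class has *weight* $\gamma$ if it is represented by a graded map $M\langle\gamma\rangle\to\mathbb C[n]$.

The twist acts trivially on $Z$, so $HC^\bullet(Z):=\mathrm{Ext}^\bullet_{A_\theta}(Z,\mathbb C)$ is defined and is a left $HC^\bullet$-module. Let $v\in HC^0(Z)$ be the quotient map $Z\to\mathbb C$. The groups (5.1) vanish in odd degrees. By the Gysin sequence, $HC^\bullet$ and $HC^\bullet(Z)$ are therefore free over $\mathbb C[u]$ and reduce to (5.1) modulo $u$.

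**Lemma 5.1.** *There is a linear map $\xi\mapsto h_\xi$ from $\mathfrak t$ to the weight zero part of $HC^2$ with the following properties.*

1. *For $f\in HC^\bullet$ of weight $\gamma$, one has $[h_\xi,f]=(\xi,\gamma)\,uf$.*
2. *One has $h_\xi v=(\xi,\rho/\ell-\rho)\,uv$.*
3. *There is a graded anti-automorphism $\sigma$ of $HC^\bullet$ and a sign $\epsilon$ with $\sigma(u)=\epsilon u$ and $\sigma(h_\xi)=-\epsilon h_\xi$.*

*Proof.* For $\nu\in\mathfrak t$, consider the weight modules of the unrolled quantum group whose weights lie in $\nu+\mathbb Z\Phi$. They are the modules over an algebra $\dot A_\nu$ with idempotents indexed by $\lambda\in\mathbb Z\Phi$, where $K_i$ acts in degree $\lambda$ by $q^{(\alpha_i,\lambda+\nu)}$. By the Poincaré–Birkhoff–Witt theorem these algebras form a flat family. The modules over $\dot A_0$ are the weight graded $A$-modules.

The unrolled category is ribbon [GePa]. Its twist is a central element $\theta_\nu$, analytic in $\nu$ and preserved by the antipode, which specialises to $\theta$ at $\nu=0$. On vectors of weight $\mu$ it acts as $q^{(\mu,\mu)}$ times a fixed expression in the $E_i,F_i,K_i^{\pm1}$. On a module of highest weight $\mu$ it is the scalar
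$$q^{(\mu,\,\mu+2(1-\ell)\rho)}.\tag{5.2}$$

Work over $\mathbb C[z]/(z^2)$ and put $\nu=z\xi/(2\ell\log q)$. For $c\in\mathbb C$, the dg algebra
$$\dot A_\nu\otimes\Lambda[e],\qquad de=(1+cz)\theta_\nu-1,$$
is a first order deformation of the graded version of $A_\theta$. Its Hochschild class gives a natural transformation $\kappa^{\xi,c}_M:M\to M[2]$ on the derived category. This is linear in $(\xi,c)$ and vanishes if $M$ lifts to the deformation [Low]. By §A.3, we have $\kappa^{0,1}=u$ after changing the sign of all the $\kappa$ if necessary. Define $h_\xi=\kappa^{\xi,0}_{\mathbb C}$.

Raising degrees by $\ell\gamma$ leaves the action of $E_i,F_i,K_i$ unchanged and multiplies $\theta_\nu$ by $q^{2\ell(\gamma,\nu)}=1+(\xi,\gamma)z$. Consequently
$$\kappa^{\xi,0}_{M\langle\gamma\rangle}=\kappa^{\xi,(\xi,\gamma)}_M=\kappa^{\xi,0}_M+(\xi,\gamma)u.$$
Naturality with respect to $f:\mathbb C\langle\gamma\rangle\to\mathbb C[n]$ gives (1).

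The module $Z$ deforms to the baby Verma module of highest weight $\nu$. By (5.2), the twist acts on it by $1+c_0z$, where $c_0=(\xi,\rho/\ell-\rho)$. So $Z$, with $e$ acting as zero, lifts to the deformation $(\xi,-c_0)$. Hence $\kappa_Z^{\xi,0}=c_0u$, and naturality with respect to $v$ gives (2).

Finally, the antipode is an anti-isomorphism $\dot A_\nu\to\dot A_{-\nu}$ preserving the twist. It exchanges the deformations $(\xi,c)$ and $(-\xi,c)$. Taking dual modules therefore induces an anti-automorphism of $HC^\bullet$ that sends $h_\xi+cu$ to $\epsilon(-h_\xi+cu)$, where the sign $\epsilon$ depends only on conventions. This is (3). ∎

**Theorem 5.2.** *The bracket of degree $-2$ on $H^\bullet_{GS}(H)=\mathbb C[\mathcal N]$ is a nonzero multiple of the Kirillov–Kostant bracket. Moreover, $HC^\bullet_{GS}(H)$ is the Rees algebra of $\mathcal U(\mathfrak g)/(\ker\chi)$, where $\chi$ is the central character of the Verma module of highest weight $\rho/\ell-\rho$.*

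*Proof.* The algebra $HC^\bullet$ is free over $\mathbb C[u]$ and commutative modulo $u$. So $(f,g)\mapsto[f,g]/u$ makes $\mathfrak L=HC^2$ a Lie algebra, which is a central extension of $\mathfrak l=H^2_{GS}(H)=\mathfrak g^*$ by $\mathbb Cu$. By Corollary 4.3, the induced bracket on $H^\bullet_{GS}(H)$ is $\{-,-\}$ up to sign.

The Lie algebra $\mathfrak l$ acts on $\mathbb C[\mathcal N]$ by degree preserving derivations. These derivations form the Lie algebra of the linear stabiliser of $\mathcal N$, which is $\mathfrak g\oplus\mathbb C$, the second summand being the Euler derivation [Sch]. We obtain a weight preserving homomorphism
$$\mathrm{ad}:\mathfrak l\to\mathfrak g\oplus\mathbb C.$$
By Lemma 5.1(1), it sends the class of $h_\xi$ to $\xi\in\mathfrak t$, and it is nonzero on each root space of $\mathfrak l$. Its image thus contains $\mathfrak g$. As $\dim\mathfrak l=\dim\mathfrak g$, it is an isomorphism onto $\mathfrak g$.

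By the Jacobi identity, $\mathrm{ad}:\mathfrak g^*\to\mathfrak g$ intertwines the coadjoint and adjoint actions. It is therefore a nonzero multiple of the isomorphism given by the Killing form. Since $\mathfrak l$ generates $\mathbb C[\mathcal N]$, the first assertion follows.

Whitehead's lemma gives $\mathfrak L=[\mathfrak L,\mathfrak L]\oplus\mathbb Cu$ with $[\mathfrak L,\mathfrak L]\cong\mathfrak g$. The projection onto $\mathbb Cu$ commutes with $\sigma$, which acts on $u$ and $h_\xi$ by opposite signs. Hence $h_\xi$ lies in $[\mathfrak L,\mathfrak L]$, where it corresponds to $\xi$.

We now have a homomorphism from the Rees algebra of $\mathcal U(\mathfrak g)$ to $HC^\bullet$. It is surjective, because it is so modulo $u$. The only $\mathfrak g$-invariants in $\mathbb C[\mathcal N]$ are the constants, so the invariants in $HC^\bullet$ are $\mathbb C[u]$. The homomorphism therefore factors through the Rees algebra of $\mathcal U(\mathfrak g)/(\ker\chi)$ for some central character $\chi$. By Kostant's theorem, this quotient has associated graded algebra $\mathbb C[\mathcal N]$. Comparing dimensions in each degree shows that we have an isomorphism.

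To determine $\chi$, consider the image of $v$ in $HC^\bullet(Z)/(u-1)$, which is nonzero by freeness. By (5.1), all weights of $HC^\bullet(Z)$ are sums of negative roots, so the positive root vectors annihilate $v$. By Lemma 5.1(2), it is a highest weight vector of weight $\rho/\ell-\rho$. ∎

**Remark 5.3.** The bracket is the action of a spherical class in $H_2(B\mathrm{Diff}_\partial W)$, where $W$ is a ball with two balls removed. Theorem 5.2 thus shows that $\mathcal Z$ does not in general factor through the bordism category in which diffeomorphism groups are replaced by mapping class groups.

**Remark 5.4.** That rotation equivariance quantises the bracket of a three-dimensional theory is a known principle [BBBDN], and the appearance of the nilpotent cone agrees with the predictions of [CDGG]. The Poisson algebra $H^\bullet_{GS}(H)$ is independent of $\ell$, whereas the character $\chi$ is not.

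## Appendix A. Homotopical tools

### A.1. Smooth families

Let $\mathrm{Cart}$ be the category of manifolds diffeomorphic to some $\mathbb R^d$. If $\mathbb F$ is a category fibred over $\mathrm{Cart}$, Thomason's theorem identifies $|\mathbb F|$ with the homotopy colimit of the presheaf $U\mapsto|\mathbb F(U)|$. For bundles with compact fibre $N$, this is $B\mathrm{Diff}(N)$.

A map of presheaves of spaces on $\mathrm{Cart}$ that is a weak equivalence on all stalks induces a weak equivalence of homotopy colimits. Indeed, stalkwise equivalences are generated by hypercovers [DHI], and the homotopy colimit of a hypercover of $U$ is weakly equivalent to $U$ [DuIs].

In Lemma 3.2, the categories $\mathbb G(U)$ are groupoids, and the homotopy fibre of $|\mathbb M(U)|\to|\mathbb G(U)|$ at a family is the classifying space of its poset of markings. The homotopy fibres on stalks are therefore given by the posets of germs.

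### A.2. The Morita category and identities

Let $\mathcal A_m$ be the category of the following data: complexes $M_{ij}$ for $0\le i\le j\le m$, with associative and unital products $M_{ij}\otimes M_{jl}\to M_{il}$, such that all the maps
$$M_{ij}\otimes^{\mathbb L}_{M_{jj}}M_{jl}\to M_{il}$$
are quasi-isomorphisms. It is symmetric monoidal under the termwise tensor product. Write $I\mapsto\mathcal A_m(I)$ for Segal's associated $\Gamma$-category.

The same definition with $D(k)$ in place of complexes gives $\infty$-categories $\mathcal A^\infty_m(I)$. Let $\mathcal T(I,m,n)$ be the space of those functors $[n]\to\mathcal A_m^\infty(I)$ whose arrows are equivalences on the algebras $M_{ii}$. These spaces present $\mathrm{Mor}(k)$; see [Hau1, §4]. The localisation functor from complexes to $D(k)$ is symmetric monoidal. It therefore induces functors $\mathcal A_m(I)\to\mathcal A^\infty_m(I)$, natural in $I$ and $m$, that invert quasi-isomorphisms.

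A non-unital category object in an $\infty$-category with finite limits is a semisimplicial object $X$ satisfying the Segal condition. A *quasi-unit* is a map $X_0\to X_1$ over the diagonal such that composition with it, on either side, is equivalent to the identity. By [Hau2], forgetting degeneracies is an equivalence from category objects onto the non-unital ones admitting a quasi-unit, with the maps that preserve quasi-units.

We apply this twice. First we apply it in the variable $n$, to spaces, and pass to the associated $\infty$-categories. The Segal condition in $m$ survives, because the level $m=0$ is constant in $n$. Then we apply it in the variable $m$, to symmetric monoidal $\infty$-categories. For bordisms the level $m=0$ is the groupoid of finite sets, which is free on one generator. Preservation of horizontal quasi-units thus needs to be checked only on a single circle.

### A.3. Circle actions

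A natural automorphism $\zeta$ of the identity functor of a category $\mathcal K$ defines an action of $\mathbb T=B\mathbb Z$. If $\mathbb Z$ acts freely on morphisms, the homotopy quotient is the ordinary category $\mathcal K/\mathbb Z$.

In the same way, $\theta$ defines an action on complexes of $A$-modules and hence on $D(A)$. A covariant functor from $\mathcal K$ is equivariant if it sends $\zeta$ to $\theta$, and a contravariant one if it sends $\zeta$ to $\theta^{-1}$. Natural transformations between such functors are automatically equivariant.

For $\mathcal K=\Lambda_\infty$, the quotient is Connes' cyclic category. Limits over $\Lambda_\infty$ agree with totalisations over $\Delta$, and this is how the totalisation of a cocyclic object acquires its circle action [NiSc, App. B]. The action induces Connes' operator, and its homotopy fixed points compute cyclic cohomology [Hoy].

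A circle action on a presentable $k$-linear $\infty$-category is a module structure over $D(k[\mathbb Z])$, and the fixed category is the fibre over $1\in\mathrm{Spec}\,k[\mathbb Z]$; see [Tel, §2]. For the action defined by $\theta$, this gives
$$D(A)^{h\mathbb T}\simeq D\big(A\otimes^{\mathbb L}_{k[\mathbb Z]}k\big)=D(A_\theta).$$
Here $H^\bullet(B\mathbb T)$ acts as the Hochschild cohomology of $k$ relative to $k[\mathbb Z]$. Its generator $u$ is, up to sign, the class that moves the point $1$ to first order, that is, the class of the deformation $de=(1+z)\theta-1$.
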